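\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fk}{\mathfrak k}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Large gaps between the eigenvalues of Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Dyson's large gap formula, with its constant factor, holds for $n\times n$ Wigner matrices whose entries have smooth densities with Gaussian tails, as long as the gap covers $o(\sqrt n)$ mean spacings. This range is optimal. As $\lambda\to\infty$ with $\lambda\le n^{1/2+c_0}$, the probability of a gap of rescaled length $\lambda$ at a bulk energy $E$ is
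\[
\bigl(\kappa_\beta+o(1)\bigr)\lambda^{\gamma_\beta}
\exp\Bigl(-\frac{\beta}{64}\lambda^2+\Bigl(\frac\beta8-\frac14\Bigr)\lambda+A_1\zeta+A_2\zeta^2\Bigr),
\qquad \zeta=\frac{\beta\lambda^2}{32n(4-E^2)},
\]
where $A_1$ and $A_2$ are explicit and depend on the fourth moment of the entries. The same proof gives pointwise asymptotics for the joint eigenvalue density, also at exponentially unlikely configurations. We use a map that opens the gap, a coupling of Dyson Brownian motions, and a Lindeberg argument with multiplicative errors.
\end{abstract}

\section{Introduction}

Wigner proposed matrices with independent entries as a model for nuclear energy levels, expecting the local behavior of the eigenvalues to be insensitive to the law of the entries. One of the first local quantities he studied was the probability that a long interval contains no eigenvalue [Wigner (1957)]. Dyson (1962) analyzed this probability for Gaussian entries, where the ordered eigenvalues have the law
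\begin{equation}\label{mu}
\mu(dx)=\frac1{Z_{n,\beta}}\prod_{i<j}|x_i-x_j|^\beta\,e^{-\beta n\sum_i x_i^2/4}\,dx
\end{equation}
with $\beta=1$ in the real case and $\beta=2$ in the complex case. Consider the interval
\begin{equation}\label{interval}
(E-a,E+a),\qquad |E|<2,\qquad \lambda=2na\sqrt{4-E^2}.
\end{equation}
Here $\lambda$ is its length in units where the mean spacing is $2\pi$. For every $\beta>0$, the rescaled points converge to the translation invariant process $\mathrm{Sine}_\beta$, along any sequence of energies that stays away from $\pm2$ [Valk\'o and Vir\'ag (2009)]. So for fixed $\lambda$ the probability that \eqref{interval} is empty has a limit $p_\lambda$. Valk\'o and Vir\'ag (2010) proved a corrected form of Dyson's prediction: as $\lambda\to\infty$,
\begin{equation}\label{dyson}
p_\lambda=\bigl(\kappa_\beta+o(1)\bigr)\lambda^{\gamma_\beta}
\exp\Bigl(-\frac{\beta}{64}\lambda^2+\Bigl(\frac\beta8-\frac14\Bigr)\lambda\Bigr),
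\qquad \gamma_\beta=\frac14\Bigl(\frac\beta2+\frac2\beta-3\Bigr),
\end{equation}
with $\kappa_\beta>0$. For the classical ensembles the constants are $\kappa_1=2^{13/24}e^{3\zeta_{\rm R}'(-1)/2}$ and $\kappa_2=2^{7/12}e^{3\zeta_{\rm R}'(-1)}$, where $\zeta_{\rm R}$ is the Riemann zeta function; see Krasovsky (2004), Ehrhardt (2006, 2007) and Deift et al.\ (2007). The first and last of these papers also give asymptotics for the circular unitary ensemble that are uniform in the size of the gap.

For non-Gaussian entries, bulk universality gives the same limit $p_\lambda$ at fixed $\lambda$ [Erd\H os et al.\ (2010), Tao and Vu (2011), Bourgade et al.\ (2016), Bourgade and Huang (2026)]. The errors in these theorems are additive and at best polynomially small, so they exceed $p_\lambda$ once $\lambda$ is a large multiple of $\sqrt{\log n}$. This is the scale of the largest gap, whose universality was studied by Landon, Lopatto and Marcinek (2020) and Bourgade (2022). Erd\H os and Xu (2023) and Bourgade, Lopatto and Zeitouni (2023) obtained tail bounds with the sharp exponent for single eigenvalues, again at polynomially small probabilities. For longer gaps, the local semicircle law of Erd\H os, Yau and Yin (2012) gives only a stretched exponential upper bound.

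We determine how long a gap can be before \eqref{dyson} ceases to be universal, and what replaces it at that point.

A \emph{Wigner matrix} is a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix $H=X/\sqrt n$ with independent centered \emph{coordinates}. The coordinates are the $X_{ii}$ and, for $i<j$, the entries $X_{ij}$ if $\beta=1$, or the real and imaginary parts of $\sqrt2X_{ij}$ if $\beta=2$. The off-diagonal coordinates have a common law of variance $1$, and the diagonal ones have a common law of positive variance. In the theorems these two laws do not depend on $n$.

Let $g_\omega$ be the centered Gaussian density of variance $\omega$. We call $H$ \emph{regular} if each of the two laws has a density of the form $g_\omega e^{\varphi}$, where each of $\varphi',\varphi'',\dots$ is bounded. For example, a bounded variable plus an arbitrarily small independent Gaussian has such a density. Set
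\[
\fs=\E X_{11}^2-\frac2\beta,\qquad \fk=\E|X_{12}|^4-1-\frac2\beta .
\]
Both vanish for the Gaussian ensembles. We will need three Chebyshev polynomials,
\[
Q_1(x)=x,\qquad Q_2(x)=x^2-2,\qquad Q_4(x)=x^4-4x^2+2 .
\]

\begin{theorem}\label{main}
Let $H$ be a regular Wigner matrix. There is $c_0>0$ such that, as $\lambda\to\infty$ with $\lambda\le n^{1/2+c_0}$, the probability that $H$ has no eigenvalue in the interval \eqref{interval} is
\begin{equation}\label{mainform}
\bigl(\kappa_\beta+o(1)\bigr)\lambda^{\gamma_\beta}
\exp\Bigl(-\frac{\beta}{64}\lambda^2+\Bigl(\frac\beta8-\frac14\Bigr)\lambda+A_1\zeta+A_2\zeta^2\Bigr),
\end{equation}
uniformly for $E$ in compact subsets of $(-2,2)$. Here $\zeta=\beta\lambda^2/(32n(4-E^2))$ and
\[
A_1=\frac2\beta-1-\fs\,Q_2(E)-\fk\,Q_4(E),\qquad
A_2=\frac{\fs}2E^2+\fk\,Q_2(E)^2-\frac{E^2}{2\beta(4-E^2)} .
\]
\end{theorem}

\begin{remark}
For $\lambda=o(\sqrt n)$, formula \eqref{mainform} is exactly \eqref{dyson}. Since $Q_2$ and $Q_4$ have no common zero, at every bulk energy the answer depends on the fourth moment once $\lambda$ is of order $\sqrt n$. At this threshold the probability is of order $e^{-cn}$. The situation resembles Cram\'er's theorem on the range in which the normal approximation has small relative error.
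\end{remark}

The proof of \eqref{dyson} rests on the density \eqref{mu}, and there is no comparable closed formula for a general Wigner matrix. Our second theorem is an asymptotic substitute. Let $\sigma$ be the semicircle law on $[-2,2]$, and define $x_i^*\in[-2,2]$ by $\sigma([-2,x_i^*])=i/n$. Let $\xi=(\xi_1,\xi_2,\xi_4)$, where
\[
\xi_k(x)=\sum_iQ_k(x_i)-n\int Q_k\,d\sigma .
\]
These traces are asymptotically independent Gaussians [Johansson (1998), Bai and Yao (2005)]. Their limiting means and variances, under $\mu$ and for $H$, are
\begin{equation}\label{MV}
\begin{aligned}
M^0&=(0,\ 2/\beta-1,\ 2/\beta-1),&\qquad M&=M^0+(0,\fs,\fk),\\
V^0_k&=2k/\beta,& V&=V^0+(\fs,2\fk,0).
\end{aligned}
\end{equation}
Let
\[
F(\xi)=\prod_{k\in\{1,2,4\}}\frac{g_{V_k}(\xi_k-M_k)}{g_{V_k^0}(\xi_k-M_k^0)} .
\]
Let $\cF$ be the continuous density of the eigenvalue law of $H$ with respect to $\mu$. It is the ratio of the two matrix densities, averaged over a conjugacy class.

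\begin{theorem}\label{density}
Let $H$ be a regular Wigner matrix. There is $c_0>0$ such that $\cF(x)=(1+o(1))F(\xi(x))$ as $n\to\infty$, uniformly on
\[
\Omega=\Bigl\{x:\ \max_i|x_i-x_i^*|\le n^{c_0-1/2},\ \ \sum_i|x_i-x_i^*|\le n^{c_0}\Bigr\}.
\]
\end{theorem}

No exceptional set is removed from $\Omega$. It contains configurations with a gap of more than $\sqrt n$ spacings, and configurations in which more than $\sqrt n$ eigenvalues coincide. A likelihood ratio built from a few cycle counts is familiar from small subgraph conditioning [Janson (1995)], where it holds in distribution rather than pointwise.

For shorter gaps no smoothness is needed.

\begin{theorem}\label{rough}
Let $H$ be a Wigner matrix whose coordinates have stretched exponential tails, and whose off-diagonal law is not supported on two points. There is $c_0>0$ such that \eqref{mainform} holds as $\lambda\to\infty$ with $\lambda\le n^{c_0}$.
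\end{theorem}

Let $\nu$ be the law $\mu$ conditioned on the gap. The probability in Theorem \ref{main} is the Gaussian gap probability times $\nu(\cF)$. Our starting point is that the map $x\mapsto\operatorname{sgn}(x)\sqrt{x^2+a^2}$, centered at $E$, carries $\mu$ to $\nu$ up to a weight of moderate size. This map is a two-sided version of the shift used at the hard edge of Laguerre ensembles [Forrester (1993)]. It gives the estimates needed to close a few loop equations, and these reduce the Gaussian gap probability to a heat equation.

The map moves the points very little in $\ell^1$. We deduce that a short run of Dyson Brownian motion turns $\nu$ into a law with a moderate density, although $\nu$ lives on an exponentially small event. The coupling in this step is that of Bourgade et al.\ (2016), and the decay estimate is in the spirit of Erd\H os and Yau (2015). The reverse heat flow of Erd\H os et al.\ (2010) supplies the time for the run.

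Finally, we compare the expectations of this density under the two ensembles. The first two moments suffice to replace a few rows by Gaussian ones, as in Huang (2022) and Himwich (2026). Rotating four such rows identifies the fourth order term of the Lindeberg expansion, and this produces $F$.

\subsection*{Open problem}
Extend Theorem \ref{main} to entries without a density. Our proof reaches only $\lambda\le n^{c_0}$ for these, and it does not cover $\pm1$ entries. We also do not obtain the further corrections that should appear between $n^{1/2+c_0}$ and macroscopic gaps.

\medskip
Section \ref{s:prelim} collects preliminary estimates. Section \ref{s:gauss} proves \eqref{mainform} for the $\beta$-ensemble. Section \ref{s:relax} treats the relaxation of $\nu$, and Section \ref{s:comp} the comparison of the entries. The three theorems are proved in Section \ref{s:proof}.

\section{Preliminary results}\label{s:prelim}

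Throughout, $n$ is large and $E$ lies in a compact interval $\mathcal K\subset(-2,2)$, which we are free to enlarge. Constants $C,c>0$ may depend on $\beta$, $\mathcal K$ and the laws of the entries. We write $\|\cdot\|_q$ for the norm of $L^q(\mu)$, and $|\cdot|_1$, $|\cdot|$, $|\cdot|_\infty$ for the $\ell^1$, $\ell^2$, $\ell^\infty$ norms of vectors. Functions of $x$ are identified with conjugation invariant functions of matrices. We set $D(x)=|x-x^*|$.

For a smooth function $\psi$ let $\nabla_\psi=\sum_i\psi(x_i)\partial_{x_i}$. The divergence of this vector field with respect to $\mu$ is
\[
\cL\psi=\frac\beta2\sum_{i,j}\frac{\psi(x_i)-\psi(x_j)}{x_i-x_j}+\Bigl(1-\frac\beta2\Bigr)\sum_i\psi'(x_i)-\frac{\beta n}2\sum_ix_i\psi(x_i),
\]
where the terms with $i=j$ mean $\psi'(x_i)$. Let $\cA$ be the event that $(b_-,b_+)$ is empty. If $\psi$ and $\Phi$ are smooth, with bounded values and derivatives on $\cA$, the divergence theorem gives
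\begin{equation}\label{loop}
\bigl(\psi(b_-)\partial_{b_-}+\psi(b_+)\partial_{b_+}\bigr)\mu(\Phi;\cA)=\mu(\Phi\,\cL\psi+\nabla_\psi\Phi;\cA).
\end{equation}
Without the restriction to $\cA$, the right side is zero.

Let $m_n(z)=n^{-1}\sum_i(x_i-z)^{-1}$, and let $m$ be the Stieltjes transform of $\sigma$. The next lemma and its proof are a special case of the local law of Bourgade, Mody and Pain (2022).

\begin{lemma}\label{local}
For $\beta>0$, $E\in\mathcal K$, $0<\eta\le1$ and $q\ge1$, we have $\|(m_n-m)(E+i\eta)\|_q\le C\sqrt q/(n\eta)$.
\end{lemma}

\begin{proof}
Let $z=E+i\eta$, $R=m_n^2+zm_n+1$ and $\psi(x)=(x-z)^{-1}$. Then $\cL\psi=-\frac\beta2n^2R-(1-\frac\beta2)nm_n'$. We have $|m_n'|\le|m_n|/\eta$ and $|m_n|^2\le C(1+|R|)$, and both $|\nabla_\psi m_n|$ and $|\nabla_\psi\bar m_n|$ are at most $|m_n|/\eta^2$. For an integer $q$, apply \eqref{loop} without a gap to $\Phi=\bar R|R|^{2q-2}$. With $\alpha=\sqrt q/(n\eta)$ and $N=\|R\|_{2q}$, H\"older's inequality gives
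\[
N^2\le C\alpha N(1+N)^{1/2}+C\alpha^2(1+N),
\]
so $N\le C(\alpha+\alpha^2)$. Now $R=(m_n-m)(m_n+m+z)$ and $\Im(m_n+m+z)\ge c$. Hence $|m_n-m|\le C\min(|R|,|R|^{1/2})$, and the lemma follows.
\end{proof}

From now on we define $\xi_k$ with a function $\tilde Q_k\in C_c^\infty$ that equals $Q_k$ on $[-4,4]$. This changes nothing on $\Omega$. The distribution function of $\Delta=\sum_i\delta_{x_i}-n\sigma$ has $L^1$ norm at most $|x-x^*|_1+4\le\sqrt nD+4$. In particular
\begin{equation}\label{xiD}
|\xi|\le C(1+|x-x^*|_1)\le C(1+\sqrt nD).
\end{equation}
For $k,l\in\{1,2,4\}$ one checks that $\int Q_k'Q_l'\,d\sigma=k^2\delta_{kl}$, that $(1-\frac\beta2)\int Q_k''\,d\sigma=\frac{\beta k}2M_k^0$, and that
\[
\int\frac{Q_k'(x)-Q_k'(y)}{x-y}\,d\sigma(y)-\frac x2Q_k'(x)=-\frac k2Q_k(x).
\]
Expand $\cL\tilde Q_k'$ in powers of $\Delta$. The term of order $n^2$ vanishes, the quadratic term is $O(1+nD^2)$, and at most $D^2$ points lie outside $[-4,4]$. With $\mathcal E=D^2+1/n$ we obtain
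\begin{equation}\label{trace}
\frac1n\cL\tilde Q_k'=-\frac{\beta k}2(\xi_k-M_k^0)+O(\mathcal E),\qquad
\frac1n\nabla_{\tilde Q_k'}\xi_l=k^2\delta_{kl}+O(\mathcal E).
\end{equation}

We use the following consequence of Theorems 2.1 and 2.2 of Erd\H os, Yau and Yin (2012). Suppose that a matrix has independent centered coordinates, with the variances of a Wigner matrix and uniformly stretched exponential tails. There is $c>0$ such that, for each fixed $0<\alpha<1/2$ and large $n$, with probability at least $1-\exp(-n^{c\alpha})$,
\begin{equation}\label{eyy}
\sup_{|E|\le4}\max_{i,j}\bigl|(H-E-in^{\alpha-1})^{-1}_{ij}\bigr|\le2,\qquad
\sqrt nD\le n^\alpha,\qquad |x-x^*|_\infty\le n^{\alpha-2/3}.
\end{equation}
Their normalization of the variances is met after multiplying $H$ by $1+O(1/n)$.

Fix a small $\varepsilon>0$ and put
\[
L=n^{\varepsilon},\qquad t=1/L,\qquad K=n^{1/200}.
\]
We take $\varepsilon$ small enough for the finitely many inequalities of the form $L^C\le n^c$ used below. Let $G$ be the Gaussian Wigner matrix with eigenvalue law $\mu$. For a matrix $H$ independent of $G$, let $H_s=e^{-s/2}H+\sqrt{1-e^{-s}}\,G$, and let $P_s$ be the corresponding Ornstein--Uhlenbeck semigroup.

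\begin{lemma}\label{reverse}
If $H$ is regular, there is a Wigner matrix $\hat H$, with uniformly sub-Gaussian coordinates whose laws depend on $n$, such that the density of $\hat H_{4t}$ is everywhere $1+O(1/n)$ times the density of $H$. Its parameters satisfy $e^{-4t}\hat\fs=\fs+O(n^{-3})$ and $e^{-8t}\hat\fk=\fk+O(n^{-3})$. For each of $\hat H$, $\hat H_t$ and $G$,
\begin{equation}\label{conc}
\PP(\sqrt nD\ge L+u)\le2e^{-cu^2},\qquad u\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Consider a coordinate with density $g_\omega h$, where $h=e^\varphi$. Let $s=O(t)$ be the variance of the Gaussian added to it in time $4t$, and let $b=1-s/\omega$. Put
\[
h_0=\sum_{j=0}^J\frac{(-s/2b)^j}{j!}h^{(2j)},\qquad f_0(y)=g_{\omega-s}(y)\,h_0(y/b).
\]
Then $f_0*g_s=g_\omega\cdot(h_0*g_{s/b})$. Since $|h^{(j)}(x+y)|\le C_je^{C|y|}h(x)$, we have $h_0=(1+O(s))h$, and Taylor's formula gives $h_0*g_{s/b}=(1+O(s^{J+1}))h$. Fix $J$ so that this error is $O(n^{-3})$.

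Add to $f_0$ an $O(n^{-3})$ combination of three fixed bump functions, so that $f_0*g_s$ has exactly the mass, mean and variance of $g_\omega h$. The ratio of these two densities is still $1+O(n^{-3})$. We take $f_0$ as the density of $e^{-2t}$ times the coordinate of $\hat H$. This proves the claims on the density and the parameters.

Mollifying $\varphi$ on a large fixed scale shows that $f_0$ is within a bounded factor of a uniformly log-concave density. It therefore satisfies a logarithmic Sobolev inequality with a uniform constant; see Chapter 5 of Bakry, Gentil and Ledoux (2014). By the Hoffman--Wielandt inequality, $\sqrt nD$ is a $C$-Lipschitz function of the coordinates. Its median is at most $L/2$ by \eqref{eyy}, so \eqref{conc} follows from Gaussian concentration.
\end{proof}

\section{Large gaps in the $\beta$-ensemble}\label{s:gauss}

In this section $\beta>0$ is arbitrary. Let $\cA_a$ be the event that \eqref{interval} is empty, let $p(E,a)=\mu(\cA_a)$, and let $\langle\cdot\rangle$ denote expectation given $\cA_a$. Set
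\[
r=\sqrt{4-E^2},\qquad \tau=na^2,\qquad b=\frac{E\tau}{4r},
\]
and define $v=v(E,a)$ by
\begin{equation}\label{vdef}
p=v\,\lambda^{\gamma_\beta}\exp\Bigl(-\frac\beta{64}\lambda^2+\Bigl(\frac\beta8-\frac14\Bigr)\lambda+\frac{2-\beta}8\tau-\frac\beta8b^2\Bigr).
\end{equation}
Since $\zeta=\beta\tau/8$, the last two terms equal $A_1\zeta+A_2\zeta^2$ with $\fs=\fk=0$.

\begin{proposition}\label{gauss}
As $na\to\infty$ with $na\le n^{0.501}$, we have $v(E,a)\to\kappa_\beta$ uniformly in $E\in\mathcal K$.
\end{proposition}

We work in the slightly larger range $1\le na\le n^{0.502}$, in which
\[
\ell:=(1+\log(na)+\tau)^4\le C(na)^{1/20}.
\]
Let
\[
\psi_k(y)=a\Bigl(\frac a{y-E}\Bigr)^k,\qquad s_k=\sum_i\Bigl(\frac a{x_i-E}\Bigr)^k,\qquad U=s_1+\frac{nEa}2 .
\]
The double sum in $\cL\psi_k$ equals $-\sum_{l=1}^ks_ls_{k+1-l}$. This gives
\begin{align}
\cL\psi_1&=-\frac{\beta\lambda^2}{32}-\frac\beta2U^2-\Bigl(1-\frac\beta2\Bigr)s_2,\label{L1}\\
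\cL\psi_2&=-\beta Us_2-(2-\beta)s_3-\frac{\beta\tau}2U+\frac{\beta\lambda b}2,\label{L2}\\
\cL\psi_3&=-\frac\beta2s_2^2-\frac{\beta\tau}2s_2-\beta Us_3-3\Bigl(1-\frac\beta2\Bigr)s_4.\label{L3}
\end{align}
For $\psi_k$, the operator on the left of \eqref{loop} is $a\partial_a$ if $k$ is odd and $a\partial_E$ if $k$ is even.

The flow of $\psi_1$, in the time $\log a$, is
\[
(T_ax)_i=E+\operatorname{sgn}(x_i-E)\sqrt{(x_i-E)^2+a^2-n^{-2}} .
\]
It maps $\cA_{1/n}$ onto $\cA_a$. The negative sign of $U^2$ in \eqref{L1} is the reason for the following lemma.

\begin{lemma}\label{open}
The law $\mu(\cdot\mid\cA_a)$ is the image under $T_a$ of a probability measure $w\mu$. For all $q\ge1$,
\[
\|w\|_q\le e^{Cq\ell},\qquad |T_ax-x|_\infty\le a,\qquad \bigl\||T_ax-x|_1\bigr\|_q\le C(\tau\log n+a\sqrt q).
\]
Moreover, $|\log v|\le C\ell$, and given $\cA_a$ the variables $U$, $s_3$, $s_2-\lambda/4$ and $s_4-\lambda/8$ have $L^4$ norms at most $C\ell$.
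\end{lemma}

\begin{proof}
Let $\Gamma$ be the positively oriented boundary of
\[
\{z:\ |\Re z|\le 1/(2n)+|\Im z|,\ |\Im z|\le2a\}.
\]
Let $u(z)=a/\sqrt{z^2+a^2-n^{-2}}$, with the branch that behaves like $a/z$ at infinity. It is analytic outside a vertical segment inside $\Gamma$, and $|u|\le3$ on $\Gamma$. For $x\in\cA_{1/n}$, Cauchy's formula gives
\[
s_k(T_ax)=\frac n{2\pi i}\oint_\Gamma u(z)^km_n(E+z)\,dz .
\]
Replace $m_n(E+z)$ by $m(E\pm i0)=(-E\pm ir)/2$, according to the sign of $\Im z$. For $k=1,2,3,4$ the right side becomes $-nEa/2$, $\lambda/4+O(1)$, $0$ and $\lambda/8+O(1)$. Indeed, the part $-E/2$ picks out the coefficient of $1/z$ at infinity. The part $\pm ir/2$ cancels for odd $k$, and for even $k$ it gives $\frac{nr}{2\pi}\int_{|y|>1/2n}u(y)^k\,dy$.

For $z\in\Gamma$ and $x\in\cA_{1/n}$ we have $|x_i-E-z|\ge|x_i-E|/3$. So $|m_n(E+z)-m_n(E+i/n)|\le C\Im m_n(E+i/n)$ when $|\Im z|\le1/n$. Hence the four variables in the statement, evaluated at $T_ax$, are at most $CY_a$ in absolute value, where
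\[
Y_a=1+\tau+|m_n(E+i/n)|+n\int_{\Gamma\cap\{|\Im z|\ge1/n\}}|(m_n-m)(E+z)|\,|dz| .
\]
Lemma \ref{local} gives $\|Y_a\|_q\le C\sqrt q\,\ell^{1/4}$.

By Liouville's formula, the Jacobian of $T_a$ with respect to $\mu$ is the exponential of the integral of $\cL\psi_1$ along the flow. By \eqref{L1}, it equals $W\exp(-\frac\beta{64}\lambda^2+(\frac\beta8-\frac14)\lambda+O(1))$, where the $O(1)$ is deterministic and, on $\cA_{1/n}$,
\[
-C\int_{1/n}^aY_{a'}^2\frac{da'}{a'}\le\log W\le C\int_{1/n}^aY_{a'}\frac{da'}{a'} .
\]
Set $W=0$ off $\cA_{1/n}$. The integral on the right has $L^q$ norm at most $C\sqrt{q\ell}$, so $\|W\|_q\le e^{Cq\ell}$. Convergence to $\mathrm{Sine}_\beta$ gives $\mu(\cA_{1/n})\ge c$, so Jensen's inequality yields $\mu(W)\ge e^{-C\ell}$. This proves the bounds on $w=W/\mu(W)$ and on $\log v$. With $q=2\ell$, H\"older's inequality gives
\[
\mu(wY_a^4)\le\|w\|_2^{2/q}\|Y_a\|_{4q}^4\le C\ell^4 .
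\]

Finally, $|(T_ax)_i-x_i|\le a^2((x_i-E)^2+a^2)^{-1/2}\le a$. Therefore
\[
|T_ax-x|_1\le C\tau\Bigl(1+\sum_\eta\Im m_n(E+i\eta)\Bigr),
\]
where the sum is over $\eta=2^ja\le1$, $j\ge0$. Lemma \ref{local} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gauss}]
Fix a sequence of energies $E_0\in\mathcal K$, and enlarge $\mathcal K$ so that they stay away from its endpoints. We use the variable $\phi=\frac n2\int_{E_0}^Er$ in place of $E$. Then $\partial:=\partial_\phi=(4a/\lambda)\partial_E$. Let $\epsilon=\ell^3/(na)$ and $\tilde U=U-b$.

\emph{A heat equation.} By \eqref{loop}, $a\partial_a\log p=\langle\cL\psi_1\rangle=\langle\cL\psi_3\rangle$. Equate \eqref{L1} and \eqref{L3}, expand around $s_2=\lambda/4$, and use Lemma \ref{open}. The result is
\[
\langle s_2\rangle=\frac\lambda4-\frac\tau2-\frac{2-\beta}{4\beta}+O(\epsilon).
\]
Insert this in \eqref{L1} and note that $(2-\beta)^2/(8\beta)=\gamma_\beta+\frac14$. Comparing with \eqref{vdef}, we get
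\begin{equation}\label{da}
a\partial_a\log v=\frac14-\frac\beta2\langle\tilde U^2\rangle-\beta b\langle\tilde U\rangle+O(\epsilon).
\end{equation}

Next apply \eqref{loop} to $\psi_2$, with $\Phi=1$ and with $\Phi=\tilde U$. By \eqref{L2}, the main part of $(4/\lambda)\cL\psi_2$ is $-\beta\tilde U+\beta b$. By \eqref{vdef}, $\partial\log(p/v)=\beta b+O(\epsilon/\ell)$. The function $U$ depends explicitly on $E$, and
\[
\nabla_{\psi_2}U+a\partial_EU=s_2-s_4+\tau/2,
\]
whose conditional mean is $\lambda/8+O(\ell)$. With $J=v\langle\tilde U\rangle$ we find
\[
\partial v=-\beta J+O(\epsilon v),\qquad \partial J=v\Bigl(\frac12-\beta\langle\tilde U^2\rangle+O(\epsilon)\Bigr).
\]
Combining this with \eqref{da} gives
\begin{equation}\label{heat}
a\partial_av=\tfrac12\partial J-\beta bJ+O(\epsilon v),\qquad \partial v=-\beta J+O(\epsilon v),\qquad |J|\le C\ell v .
\end{equation}
This is a heat equation with drift, in which $a$ decreases as time increases.

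\emph{Gaussian averages.} Let $b_0(a)$ be the value of $b$ at $E_0$, and set
\[
\bar v(a,h,\omega)=\int v(\phi,a)\,k\,d\phi,\qquad k=g_\omega\bigl(\phi-h+b_0(a)/2\bigr).
\]
The integral is over the image of $\mathcal K$. Assume that $|h|\le n^{1/4}$ and $(na)^{-1/2}\le\omega\le C\log n$. The endpoints of the integral are then at distance at least $cn$ from the center of $k$, so boundary terms are negligible.

Let $\omega$ vary with $a$ so that $a\partial_a\omega=1/\beta$. Then $a\partial_ak=\frac1{2\beta}\partial^2k+b_0\partial k$. Integration by parts and \eqref{heat} give
\[
a\frac{d\bar v}{da}=\int\beta(b_0-b)Jk\,d\phi+O\Bigl(\epsilon\int v\,(|\partial k|+\ell k)\,d\phi\Bigr).
\]
We have $|b-b_0|\le C\tau|\phi|/n$. Since $|\log v|\le C\ell$, under the normalized weight $vk$ the mean distance from $\phi$ to the center of $k$ is $O(\sqrt{\ell\omega})$. Therefore $a\,d\log\bar v/da=O((na)^{-1/2})$. With $na_*=n^{0.502}$, integration yields
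\begin{equation}\label{conserve}
\bar v(a,h,\omega)=\bigl(1+O((na)^{-1/2})\bigr)\,\bar v\bigl(a_*,h,\omega+\beta^{-1}\log(a_*/a)\bigr).
\end{equation}

\emph{Identification of the limit.} Take $a$ as in the statement. For bounded $\lambda$, the convergence $p(E,a)\to p_\lambda$ is uniform in $E$ and $\lambda$. By \eqref{dyson} we can thus choose $a_1\le a$, with $na_1\to\infty$ and $na_1\le\log n$, such that $v(\cdot,a_1)\to\kappa_\beta$ uniformly on $\mathcal K$. Let $S=\beta^{-1}\log(na_*)$ and $h_0=b_0(a)/2$. Consider the positive measures
\[
\mathfrak m_n(dy)=v\bigl(h_0-b_0(a_*)/2+y\sqrt S,\ a_*\bigr)\,dy .
\]
Apply \eqref{conserve} to $\bar v(a_1,h_0+z\sqrt S,1)$. For every real $z$ this gives
\[
\int g_{\omega_1}(y-z)\,\mathfrak m_n(dy)\to\kappa_\beta,\qquad\text{where }\ \omega_1=\frac{1+\beta^{-1}\log(a_*/a_1)}S\to1 .
\]
So the Laplace transforms of the finite measures $g_{\omega_1}\mathfrak m_n$ converge to that of $\kappa_\beta g_1(y)\,dy$, and these measures converge weakly.

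By \eqref{heat}, $|\partial\log v|\le C\ell$. Hence $v(E_0,a)=(1+o(1))\,\bar v(a,h_0,(na)^{-1/2})$. By \eqref{conserve} this is $(1+o(1))\int g_{\omega_2}\,d\mathfrak m_n$, where $1/502\le\omega_2\le\omega_1$. The functions $g_{\omega_2}/g_{\omega_1}$ are uniformly bounded and equicontinuous, so the last integral tends to $\kappa_\beta$.
\end{proof}

\section{Relaxation of the conditioned ensemble}\label{s:relax}

From now on $\beta\in\{1,2\}$. Call a law $\nu$ \emph{admissible} if it is the image of a probability measure $w\mu$ under a map $T$ into ordered configurations of distinct points, and for all $q\ge1$,
\begin{equation}\label{adm}
\|w\|_q\le e^{qL},\qquad |Tx-x|_\infty\le Ln^{-1/2},\qquad \bigl\||Tx-x|_1\bigr\|_q\le L\bigl(1+\sqrt{q/n}\bigr).
\end{equation}
We set $Tx=x$ where $w=0$. By Lemma \ref{open}, $\mu(\cdot\mid\cA_a)$ is admissible if $na\ge1$ and $\tau\le2L^{1/5}$.

Under the semigroup $P_s$ the eigenvalues follow Dyson's equation
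\[
dx_i=\sqrt{\frac2{\beta n}}\,dB_i+\Bigl(\frac1n\sum_{j\ne i}\frac1{x_i-x_j}-\frac{x_i}2\Bigr)ds,
\]
which has a unique strong solution without collisions [Anderson, Guionnet and Zeitouni (2010), Section 4.3]. Let $x(s)$ be a stationary solution. Let $y(s)$ be the solution started from $Tx(0)$ and driven by the same Brownian motions. Under the weight $w(x(0))$, the law of $y(s)$ is $\nu_s=\nu P_s$. The difference $d=y-x$ satisfies
\begin{equation}\label{parab}
\dot d_i=-\frac{d_i}2-\frac1n\sum_{j\ne i}\frac{d_i-d_j}{(x_i-x_j)(y_i-y_j)} .
\end{equation}
The rates are positive and symmetric, so $|d|_1$, $|d|$ and $|d|_\infty$ are nonincreasing.

By \eqref{adm} and Markov's inequality,
\begin{equation}\label{d1}
\PP\bigl(|d(0)|_1\ge uL\bigr)\le e^{-cnu^2},\qquad u\ge6 .
\end{equation}
We have $D(y(s))\le D(x(s))+|d(0)|$ and $|d(0)|^2\le Ln^{-1/2}|d(0)|_1$. So \eqref{conc}, \eqref{d1} and the Cauchy--Schwarz inequality give $\nu_s(D\ge u)\le e^{-cnu^2}$ for $u\ge n^{-1/5}$. Together with \eqref{xiD}, this implies
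\begin{equation}\label{err}
\nu_s\bigl(\mathcal Ee^{\theta\cdot\xi}\bigr)\le Cn^{-2/5}\,\nu_s\bigl(e^{\theta\cdot\xi}\bigr),\qquad s\ge0,\quad |\theta|\le n^{1/10}.
\end{equation}

\begin{lemma}\label{smooth}
If $\nu$ is admissible, then $\nu_{3t}$ and $\nu_{4t}$ have densities $h_{3t}$ and $h_{4t}=P_th_{3t}$ with respect to $\mu$. Both are at most $\exp(CL^{21}+CnD^2/L)$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{dt}
\PP\bigl(n|d(t)|^2>2L^{18}\bigr)\le e^{-cnL^8}.
\end{equation}
Call $s$ a good time if $D(x(s))\le L^4$. By \eqref{conc}, Markov's inequality and \eqref{d1}, outside an event of probability $e^{-cnL^8}$, at least half of $[0,t]$ is good and $|d(0)|_1\le L^5$.

At a good time, discard the indices with $|x_i-x_i^*|>L^{-4}$. There are at most $L^{16}$ of them, and they contribute at most $L^{18}$ to $n|d|^2$. Split $\{1,\dots,n\}$ into blocks of consecutive indices, with sizes between $nL^{-6}$ and $3nL^{-6}$. Each block keeps at least half of its indices. Since $|x_i^*-x_j^*|\le C(|i-j|/n)^{2/3}$, two kept indices of one block satisfy $|x_i-x_j|+|y_i-y_j|\le CL^{-4}$. For the kept part $B$ of each block, use the identity
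\[
\sum_{i,j\in B}(d_i-d_j)^2=2|B|\sum_{i\in B}d_i^2-2\Bigl(\sum_{i\in B}d_i\Bigr)^2 .
\]
Then \eqref{parab} gives, at good times,
\[
\frac d{ds}\,n|d|^2\le-\sum_{i\ne j}\frac{(d_i-d_j)^2}{(x_i-x_j)(y_i-y_j)}\le-cL^2\bigl(n|d|^2-L^{18}-2L^6|d|_1^2\bigr).
\]
Since $n|d|^2$ is nonincreasing and at most $nL^2$, this proves \eqref{dt}.

The Cameron--Martin formula and H\"older's inequality give the Harnack inequality of Wang (1997): for invariant $f\ge0$ and $q>1$,
\begin{equation}\label{harnack}
P_sf(y)\le\bigl(P_sf^q(x)\bigr)^{1/q}\exp\Bigl(\frac{n|x-y|^2}{(q-1)s}\Bigr).
\end{equation}
Let $p=L^2$, and let $q$ be the conjugate exponent. Since $x(t)$ has law $\mu$,
\[
\nu_{2t}(f)=\E\bigl[w(x(0))P_tf(y(t))\bigr]\le\|f\|_q\,\|w\|_{2p}\,\bigl(\E\, e^{2p^2n|d(t)|^2/t}\bigr)^{1/2p}.
\]
The exponent in the last expectation never exceeds $2nL^7$. So \eqref{dt} and duality show that $\nu_{2t}$ has a density $h_{2t}$ with $\|h_{2t}\|_p\le\exp(CL^{21})$.

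For $s\in\{t,2t\}$, choose $x$ with $\sqrt nD(x)\le2L$ and $P_sh_{2t}^p(x)\le2\|h_{2t}\|_p^p$. Now \eqref{harnack}, with exponent $p$, gives the stated bound on $P_sh_{2t}$.
\end{proof}

We say that the traces under $\nu$ are \emph{modeled on} a Gaussian vector $N$ with independent components if
\[
\nu(e^{\theta\cdot\xi})=(1+o(1))\,\E e^{\theta\cdot N}\qquad\text{uniformly for }|\theta|\le n^{1/10}.
\]
The law of $N$ may depend on $n$ and may be degenerate. Let $N(s)$ be the Ornstein--Uhlenbeck process started from $N$ whose $k$th component has drift $-\frac k2(N_k-M_k^0)$ and stationary variance $V_k^0$.

\begin{lemma}\label{traces}
\textup{(a)} If $\nu$ is admissible and its traces are modeled on $N$, then the traces under $\nu_{4t}$ are modeled on $N(4t)$.

\textup{(b)} If $na\to\infty$ and $\tau\le L^{1/5}$, then the traces under $\mu(\cdot\mid\cA_a)$ are modeled on the vector with means $M_k^0-\zeta V_k^0Q_k(E)$ and variances $V_k^0$.
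\end{lemma}

\begin{proof}
(a) The generator of Dyson's equation is $(\beta n)^{-1}$ times the $\mu$-divergence of the gradient. Put $\theta_k(s)=e^{-k(4t-s)/2}\theta_k$. By \eqref{trace} and \eqref{err},
\[
\frac d{ds}\log\nu_s\bigl(e^{\theta(s)\cdot(\xi-M^0)}\bigr)=\sum_k\frac{k^2}\beta\theta_k(s)^2+O(n^{-1/5}).
\]
The process $N(s)$ satisfies the same identity with no error. Integrate over $[0,4t]$.

(b) We use the change of variables of Johansson (1998), and let it move the gap. Let $\psi=-\sum_k\frac2{\beta k}\theta_k\tilde Q_k'$. Move the endpoints of \eqref{interval} along the vector field $\psi/n$ for time $s\in[0,1]$, and let $\cA(s)$ be the resulting gap event. Each law $\mu(\cdot\mid\cA(s))$ is admissible. By \eqref{loop}, \eqref{trace} and \eqref{err},
\[
\frac d{ds}\log\mu\bigl(e^{(1-s)\theta\cdot(\xi-M^0)};\cA(s)\bigr)=-(1-s)\sum_kV_k^0\theta_k^2+O(n^{-1/5}).
\]
Therefore
\[
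\bigl\langle e^{\theta\cdot(\xi-M^0)}\bigr\rangle=(1+o(1))\,e^{\sum_kV_k^0\theta_k^2/2}\,\frac{\mu(\cA(1))}{\mu(\cA(0))}.
\]
The flow multiplies $\lambda$ by
\[
1+\frac{(r\psi)'(E)}{nr}+O\Bigl(\frac{|\theta|a^2}n+\frac{|\theta|^2}{n^2}\Bigr),
\]
and Chebyshev's equation reads $(rQ_k')'=-k^2Q_k/r$. In \eqref{vdef}, only the term $-\beta\lambda^2/64$ changes by more than $o(1)$. By Proposition \ref{gauss}, the last ratio is $(1+o(1))\exp(-\zeta\sum_kV_k^0\theta_kQ_k(E))$.
\end{proof}

\section{Comparison of the matrix entries}\label{s:comp}

Let $\hat H$ be the matrix of Lemma \ref{reverse}. Define $\hat F$ as $F$, but with the parameters $\hat\fs,\hat\fk$. We regard $\hat F$ and the cutoff $\chi=\exp(-|\xi|^4/L^{48})$ as functions of the matrix. Note that $\chi\hat F\le\exp(CL^{48})$.

\begin{proposition}\label{compare}
Uniformly over invariant functions $f$ with $e^{-L^{50}}\le f\le e^{L^{50}}$,
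\[
\E\bigl[(\chi P_tf)(\hat H)\bigr]=\bigl(1+O(n^{-1/4})\bigr)\,\mu\bigl(\chi\hat F\,P_tf\bigr).
\]
\end{proposition}

Denote the coordinates by $X_e$, and let $\partial_e=\partial/\partial X_e$. Call a matrix \emph{good} if $\|H\|\le3$, $|\xi|\le K$, and all entries of $(H-E-iK/n)^{-1}$ have modulus at most $3$ for $|E|\le4$. Put $\delta=K^4/\sqrt n$. A smooth positive invariant function $\Phi$ is \emph{tame} if:
\begin{itemize}
\item[(A)] $\Phi$ and its derivatives up to order $20$ are bounded by $e^{CL^{50}}$, and $\Phi\ge e^{-CL^{50}}$ when $|\xi|\le L$;
\item[(B)] at good matrices, $|\partial_{e_1}\cdots\partial_{e_k}\Phi|\le C\delta^k\Phi$ for $k\le20$.
\end{itemize}
For $0\le\rho\le1$, let $F_\rho$ be the function $F$ with parameters $\rho\hat\fs,\rho\hat\fk$.

\begin{lemma}\label{tame}
For $f$ as in Proposition \ref{compare}, the functions $\Phi_\rho=\chi\,(F_1/F_\rho)\,P_tf$ are tame, uniformly in $\rho$.
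\end{lemma}

\begin{proof}
Condition (A) is immediate. The logarithm of $\chi F_1/F_\rho$ is a quartic polynomial in $\xi$ with bounded coefficients, and at good matrices the derivatives of $\xi$ of order $k$ are $O(n^{-k/2})$. So it suffices to prove (B) for $u=P_tf$.

Let $H$ be good, with eigenvalues $x_j$, and let $\eta=K/n$. The spectral measure of $H$ at any basis vector gives mass at most $C\eta$ to each interval of length $\eta$. So each such interval contains at most $CK$ eigenvalues, and
\begin{equation}\label{res}
\max_{i,j}\bigl|(H-z)^{-1}_{ij}\bigr|\le C\Bigl(\frac\eta{\min_j|z-x_j|}+\log n\Bigr).
\end{equation}

Let $B$ be a complex matrix, symmetric if $\beta=1$, that is supported on at most $40$ rows and columns and has $\|B\|\le K^{-4}$. By \eqref{res}, for $0\le s\le1$ the spectrum of $H+sB$ lies in the union of the discs of radius $CK^{-4}\eta$ about the $x_j$. A connected component of this union contains at most $CK$ of the $x_j$, since otherwise too many would lie in an interval of length $\eta$. By continuity in $s$, the eigenvalues of $H+B$ can be written as $x_j+z_j$ with $|z_j|\le CK^{-2}/n$. Thus $n|z|^2\le CK^{-4}$.

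Being a Gaussian convolution, $u$ extends to an entire function of the coordinates. Its Taylor coefficients are invariant polynomials, hence polynomials in traces of powers. So its value at a complex matrix depends only on the characteristic polynomial. The Cameron--Martin formula now gives
\[
u(H+B)=u\bigl(\operatorname{diag}(x+z)\bigr)=\E\Bigl[f\bigl(e^{-t/2}\operatorname{diag}(x)+\sqrt{1-e^{-t}}\,G\bigr)\,e^{Z-\E Z^2/2}\Bigr],
\]
where $Z=\frac{\beta n}{2\sqrt{e^t-1}}\sum_jz_jG_{jj}$ is Gaussian with $\E|Z|^2\le Cn|z|^2/t\le K^{-3}$. Splitting according to whether $|Z|\le1$, we get
\[
|u(H+B)|\le Cu(H)+Ce^{L^{50}-cK^3}\le Cu(H).
\]
Cauchy's estimates on a polydisc of radius $c/\delta$ give (B).
\end{proof}

Consider a matrix with independent centered coordinates and uniformly stretched exponential tails, having the variances of a Wigner matrix in all but a bounded number of coordinates. By \eqref{eyy} and the resolvent identity, the following holds outside an event of probability $e^{-L^{51}}$. All coordinates lie in $[-K,K]$, and every matrix obtained by resetting a bounded number of them within $[-K,K]$ is good. On these matrices a tame $\Phi$ varies by a factor $1+O(K\delta)$. By (A), the exceptional event contributes less than $\E\Phi$ times any power of $1/n$. This gives the following rule.
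\begin{itemize}
\item[(T)] Let $\Psi$ be a derivative of order $j$ of a tame $\Phi$. Let $S$ be a bounded set of coordinates, and let $q$ be a fixed polynomial in them. If $j+k\le20$, then replacing $\Psi$ by its Taylor polynomial of degree $k-1$ at $X_S=0$ changes $\E[q(X_S)\Psi]$ by $O(\delta^{j+k}\E\Phi)$.
\end{itemize}

Let $\E_\rho$ refer to the ensemble in which each coordinate, independently, is sampled from $\hat H$ with probability $\rho$ and from $G$ otherwise. Fix at most four rows. A \emph{hybrid} is obtained by giving some coordinates in these rows the law they have in $G$ or in $\hat H$, and setting at most eight of them to zero.

\begin{lemma}\label{hybrid}
Let $\Phi$ be tame, let $\Psi=\partial_{e_1}\cdots\partial_{e_j}\Phi$ with $0\le j\le4$, and let $\E'$ refer to a hybrid. Then
\begin{equation}\label{rows}
\E'\Psi=\E_\rho\Psi+O\bigl(n\delta^{3+j}\,\E_\rho\Phi\bigr).
\end{equation}
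If $k\ge1$ of the fixed rows each occur an odd number of times among the indices of $e_1,\dots,e_j$, then
\begin{equation}\label{parity}
\E'\Psi=O\bigl(((n\delta^3)^k+\delta^3)\,\delta^j\,\E_\rho\Phi\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By (T), changing the law of one off-diagonal coordinate, with its first two moments kept, costs $O(\delta^{3+j})$ times the current expectation of $\Phi$. There are $O(n)$ such changes. There are $O(1)$ other changes, each of cost $O(\delta^{1+j})$. The case $j=0$ shows that the expectations of $\Phi$ in all hybrids are comparable, and \eqref{rows} follows.

For \eqref{parity}, first make Gaussian the nonzero coordinates that join two odd rows. This costs $O(\delta^{3+j})$. The remaining nonzero off-diagonal coordinates of the odd rows form $k$ disjoint sets. If one of these sets is entirely Gaussian, then the expectation of $\Psi$ vanishes, by changing the sign of that row and column. So on each set we may replace the law by its difference from the Gaussian law. Telescoping gives $O(n^k)$ terms. In each term, $k$ distinct coordinates carry signed measures that annihilate quadratic polynomials. By (T), each term is $O(\delta^{3k+j}\E_\rho\Phi)$.
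\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
Let $\Phi$ be tame, and write $\approx$ for equality up to $O(n^{-1/4}\E_\rho\Phi)$. The relative errors below are at most $CK^{36}n^{-1/2}$. In this proof, $M_k$ and $V_k$ are given by \eqref{MV} with the parameters $\rho\hat\fs,\rho\hat\fk$. The letters $e,e'$ denote off-diagonal coordinates. We write $\partial_{ij}=\partial/\partial X_{ij}$, which is a Wirtinger derivative if $\beta=2$ and $i\ne j$.

\emph{The Lindeberg expansion.} The derivative of $\E_\rho\Phi$ in $\rho$ is the sum, over all coordinates, of the effect of changing that coordinate from $G$ to $\hat H$. The fourth cumulant of an off-diagonal coordinate of $\hat H$ is $\beta\hat\fk$. We apply (T) and discard the third order terms by \eqref{parity}:
\begin{equation}\label{lind}
\frac d{d\rho}\E_\rho\Phi\approx\frac{\hat\fs}2\sum_i\E_\rho\partial_{ii}^2\Phi+\frac{\beta\hat\fk}{24}\sum_e\E_\rho\partial_e^4\Phi .
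\end{equation}

\emph{Rotating four rows.} Let $i,j,k,l$ be distinct, let $e$ be a coordinate of $X_{ij}$, and let $e'$ be a coordinate of $X_{kl}$. Let $\E'$ refer to the hybrid in which these four rows are Gaussian. Its law is invariant under orthogonal or unitary conjugation on the four indices. For a self-adjoint $B$ supported on this block, $\E'\partial_B^2\Phi$ and $\E'\partial_B^4\Phi$ are therefore invariant polynomials in $B$. The first is a combination of $(\Tr B)^2$ and $\Tr B^2$. When $\Tr B=0$, the second is a combination of $(\Tr B^2)^2$ and $\Tr B^4$. By checking on these four polynomials, we obtain
\[
\E'\partial_{ii}^2\Phi=\E'\Bigl[\partial_{ii}\partial_{jj}\Phi+\frac\beta2\partial_e^2\Phi\Bigr],\qquad
\E'\partial_e^4\Phi=\E'\Bigl[3\partial_e^2\partial_{e'}^2\Phi+\frac6\beta\partial_{ij}\partial_{jk}\partial_{kl}\partial_{li}\Phi\Bigr].
\]
Let $\Lambda_1,\dots,\Lambda_4$ be the averages, over all such choices, of
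\[
n\E_\rho\partial_{ii}\partial_{jj}\Phi,\qquad n\E_\rho\partial_e^2\Phi,\qquad n^2\E_\rho\partial_e^2\partial_{e'}^2\Phi,\qquad n^2\E_\rho\partial_{ij}\partial_{jk}\partial_{kl}\partial_{li}\Phi .
\]
There are $\beta n(n-1)/2$ off-diagonal coordinates. So \eqref{rows} and \eqref{lind} give
\begin{equation}\label{lind2}
\frac d{d\rho}\E_\rho\Phi\approx\frac{\hat\fs}2\Lambda_1+\frac{\beta\hat\fs}4\Lambda_2+\frac{\beta^2\hat\fk}{16}\Lambda_3+\frac{\beta\hat\fk}8\Lambda_4 .
\end{equation}

\emph{Removing the derivatives.} Define
\[
Z_1=\frac1{\sqrt n}\sum_iX_{ii},\qquad Z_2=\frac2{\beta n}\sum_e(X_e^2-1),\qquad Z_4=\frac1{n^2}\sum_{i,j,k,l\text{ distinct}}X_{ij}X_{jk}X_{kl}X_{li}.
\]
We have $\E_\rho X_{ii}^2=V_1$ and $\E_\rho X_e^4-1=\beta V_2/2$. Applying (T) to each summand gives
\begin{align*}
\E_\rho[(Z_1^2-V_1)\Phi]&\approx V_1^2\Lambda_1,& \E_\rho[Z_2\Phi]&\approx\tfrac14\beta V_2\Lambda_2,\\
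\E_\rho[(Z_2^2-V_2)\Phi]&\approx\tfrac1{16}\beta^2V_2^2\Lambda_3,& \E_\rho[Z_4\Phi]&\approx\Lambda_4 .
\end{align*}
For $Z_1$ and $Z_4$, the first nonzero Taylor term suffices. For $Z_2$, the term with $\partial_e\Phi$ is removed by \eqref{parity}. In $Z_2^2$ there are three kinds of pairs.
\begin{itemize}
\item The pairs $e=e'$ give $V_2\E_\rho\Phi$.
\item Two coordinates of one entry give $O(\delta^2\E_\rho\Phi)$, and there are $O(n^2)$ such pairs. The $O(n^3)$ pairs with one common index give $O((\delta^3+n^2\delta^8)\E_\rho\Phi)$ each, by \eqref{parity}. Both contributions are negligible.
\item Disjoint pairs produce the terms $\partial_e^j\partial_{e'}^{j'}\Phi$ with $j,j'\ge1$ and $j+j'\le4$. The cases $(1,1)$, $(1,3)$ and $(3,1)$ have four odd rows, and $(1,2)$ and $(2,1)$ have two. By \eqref{parity}, only $(2,2)$ remains.
\end{itemize}
Now \eqref{lind2} becomes
\begin{equation}\label{score}
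\frac d{d\rho}\E_\rho\Phi\approx\E_\rho\Bigl[\Phi\cdot\Bigl(\frac{\hat\fs}2\,\frac{Z_1^2-V_1}{V_1^2}+\hat\fs\,\frac{Z_2}{V_2}+\hat\fk\,\frac{Z_2^2-V_2}{V_2^2}+\hat\fk\,\frac{Z_4}{V_4}\Bigr)\Bigr].
\end{equation}
The expression in parentheses is $\partial_\rho\log F_\rho$, with $\xi_k-M_k$ replaced by $Z_k$.

\emph{Conclusion.} Let $H^\circ$ be the off-diagonal part of $H$, and let $r_i=\sum_j|H^\circ_{ij}|^2-1$. When $\|H\|\le4$, we have $\xi_1=Z_1$, $\xi_2=Z_2-1+\sum_iH_{ii}^2$ and
\begin{align*}
\xi_4=Z_4&+2\sum_ir_i^2-\sum_{i,j}|H^\circ_{ij}|^4+4\sum_iH_{ii}\bigl((H^\circ)^3\bigr)_{ii}\\
&+4\sum_ir_iH_{ii}^2+2\sum_{i,j}H_{ii}H_{jj}|H^\circ_{ij}|^2+\sum_iH_{ii}^4 .
\end{align*}
The polynomials added to $Z_2$ and $Z_4$ have means $M_2+O(1/n)$ and $M_4+O(1/n)$. After centering, they are sums of multilinear forms in independent centered variables, each of variance $O(1/n)$. Repeated use of Burkholder's inequality bounds their $L^q$ norms by $Cq^Cn^{-1/2}$. Hence $|\xi_k-M_k-Z_k|\le K/\sqrt n$ outside an event of probability $e^{-L^{51}}$.

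So the right side of \eqref{score} is $\approx\E_\rho[\Phi\,\partial_\rho\log F_\rho]$. For $\Phi=\Phi_\rho$ this cancels the term $\E_\rho[\partial_\rho\Phi_\rho]$, and we get
\[
\frac d{d\rho}\log\E_\rho\Phi_\rho=O(n^{-1/4}).
\]
Since $F_0=1$ and $F_1=\hat F$, integrating over $[0,1]$ proves the proposition.
\end{proof}

\section{The proof of the main theorem}\label{s:proof}

Theorems \ref{main} and \ref{density} are both special cases of the next statement.

\begin{proposition}\label{transfer}
Let $H$ be regular and let $\nu$ be admissible. Suppose that the traces under $\nu$ are modeled on $N$, with $|\E N|\le L$ and $\operatorname{Var}N_k\le V_k^0$. Then $\nu(\cF)=(1+o(1))\,\E F(N)$.
\end{proposition}

\begin{proof}
Jensen's inequality gives $\E F(N)\ge e^{-CL^2}$, so additive errors $O(e^{-L^3})$ can be ignored. Let $\hat\cF$ be the eigenvalue density of $\hat H$ with respect to $\mu$. The semigroup is reversible and commutes with conjugation. So Lemma \ref{reverse} gives $\cF=(1+O(1/n))P_{4t}\hat\cF$ at every point, and
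\[
\nu(\cF)=(1+o(1))\,\nu_{4t}(\hat\cF)=(1+o(1))\,\E h_{4t}(\hat H).
\]

By Lemma \ref{smooth} and \eqref{conc}, the second moments of $h_{3t}$ and $h_{4t}$ under $\hat H$, $\hat H_t$ and $G$ are at most $\exp(CL^{21})$. The event $|\xi(\hat H)|>L^{11}$ has probability at most $\exp(-cL^{22})$, and off this event $\chi=1+o(1)$. So we may insert $\chi$ in the last expectation.

Let $f$ be $h_{3t}$ truncated to the interval $[e^{-L^{50}},e^{L^{50}}]$. Then $|f-h_{3t}|\le e^{-L^{50}}(1+h_{3t}^2)$. Since $\chi\hat F\le\exp(CL^{48})$, we may replace $P_tf$ by $h_{4t}$ on both sides of Proposition \ref{compare}. We conclude that
\begin{equation}\label{almost}
\nu(\cF)=(1+o(1))\,\nu_{4t}(\chi\hat F)+O(e^{-L^3}).
\end{equation}

By Lemma \ref{traces}(a), the traces under $\nu_{4t}$ are modeled on $N'=N(4t)$, whose variances satisfy $\upsilon_k\le V_k^0$. The function $\log\hat F$ is quadratic, with a diagonal Hessian whose entries are $\alpha_k=1/V_k^0-1/\hat V_k$. Here $\hat M,\hat V$ are given by \eqref{MV} for $\hat H$. Since $1-\alpha_k\upsilon_k\ge c$, there is a point $z$ with $|z|\le CL$ such that
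\[
z_k=\E N_k'+\upsilon_k\theta_k,\qquad\text{where }\theta=\nabla\log\hat F(z).
\]
We have
\[
\hat F(\xi)=\hat F(z)\,e^{\theta\cdot(\xi-z)}\exp\Bigl(\frac12\sum_k\alpha_k(\xi_k-z_k)^2\Bigr).
\]

Tilt both $\nu_{4t}$ and the law of $N'$ by the linear exponential. The normalizing constants are asymptotically equal. Along any subsequence on which $\upsilon$ converges, the tilted laws of $\xi-z$ and $N'-z$ have the same centered Gaussian limit, and $\chi\to1$ in probability.

It remains to check that $\chi$ times the quadratic exponential is uniformly integrable. By Chernoff's bound, for $|y|\le CL^{24}$ the tilted probability that $\xi-z$ lies in the unit cube at $y$ is at most $C\exp(-\sum_ky_k^2/2V_k^0+C|y|)$. So this cube contributes at most $C\exp(-\sum_ky_k^2/2\hat V_k+C|y|)$, which is summable. For larger $|y|$ the integrand is at most $1$. Therefore
\[
\nu_{4t}(\chi\hat F)=(1+o(1))\,\E\hat F(N').
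\]

The process $N(s)$ is reversible. In time $4t$ it carries the Gaussian law with means $\hat M$ and variances $\hat V$ to the law given by \eqref{MV} with the parameters $e^{-4t}\hat\fs$ and $e^{-8t}\hat\fk$. By Lemma \ref{reverse} these equal $\fs$ and $\fk$ up to $O(n^{-3})$. Hence $\E\hat F(N')=(1+o(1))\E F(N)$, and \eqref{almost} completes the proof.
\end{proof}

In the three proofs below we take $c_0=\varepsilon/20$.

\begin{proof}[Proof of Theorem \ref{main}]
We have $\tau\le CL^{1/10}$, so $\nu=\mu(\cdot\mid\cA_a)$ is admissible. The gap probability of $H$ is $p(E,a)\,\nu(\cF)$. By Lemma \ref{traces}(b), Proposition \ref{transfer} applies with the Gaussian law of means $M^0$ and variances $V^0$, tilted by $e^{\theta\cdot\xi}$ with $\theta_k=-\zeta Q_k(E)$. The definition of $F$ gives
\begin{align*}
\log\E F(N)&=\sum_k\Bigl(\theta_k(M_k-M_k^0)+\frac12\theta_k^2(V_k-V_k^0)\Bigr)\\
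&=-\zeta\bigl(\fs\,Q_2(E)+\fk\,Q_4(E)\bigr)+\zeta^2\Bigl(\frac\fs2E^2+\fk\,Q_2(E)^2\Bigr).
\end{align*}
Together with \eqref{vdef} and Proposition \ref{gauss}, this is \eqref{mainform}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
By continuity, it suffices to consider a sequence of configurations $y\in\Omega$ with distinct points. By \eqref{eyy}, $\mu(\Omega)\to1$. Take $w=\mathbf 1_\Omega/\mu(\Omega)$ and $Tx=y$ on $\Omega$. This shows that the point mass at $y$ is admissible. Its traces are modeled on the constant vector $\xi(y)$, which has norm at most $L$ by \eqref{xiD}. Proposition \ref{transfer} gives $\cF(y)=(1+o(1))F(\xi(y))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rough}]
We use four moment matching, as in Tao and Vu (2011). The third and fourth moments of an off-diagonal coordinate satisfy $m_4>m_3^2+1$. This strict inequality survives the removal of a small Gaussian component, and any such moments are attained by a three-point law. So there is a regular Wigner matrix $H'$ that matches $H$ to four moments off the diagonal and to two moments on it. By (T), replacing the coordinates one at a time gives
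\begin{equation}\label{four}
\E\Phi(H)=\bigl(1+O(n^2\delta^5+n\delta^3)\bigr)\E\Phi(H')
\end{equation}
for every tame $\Phi$.

Let $\eta_0=1/(Kn)$ and $a'\in\{a-\eta_0,a\}$. Choose a function $0\le f\le1$ that equals $1$ within distance $a'$ of $E$, vanishes beyond distance $a'+\eta_0$, and satisfies $|f^{(j)}|\le C_j\eta_0^{-j}$. Then $f'$ has an almost analytic extension supported in a set of area $O(\eta_0^2)$ inside $\{|\Im z|\le\eta_0\}$, whose $\bar\partial$-derivative is at most $C\eta_0^{-2}(|\Im z|/\eta_0)^{20}$. At good matrices, the Helffer--Sj\"ostrand formula and \eqref{res} bound the derivatives of $\Tr f(H)$ of order $1\le k\le20$ by $C(K^2/\sqrt n)^k$. Hence
\[
\Phi=e^{-K\Tr f(H)}+e^{-L^{50}}
\]
is tame. It also satisfies
\[
\mathbf 1_{\cA_{a'+\eta_0}}\le\Phi\le\mathbf 1_{\cA_{a'}}+2e^{-L^{50}} .
\]
Apply \eqref{four} for both values of $a'$, and then Theorem \ref{main} to $H'$. Since $\lambda\le L$, the additive error is negligible, and changing $a$ by $\eta_0$ changes \eqref{mainform} by a factor $1+O(\lambda/K)$. This proves the theorem.
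\end{proof}

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Anderson, G. W., Guionnet, A. and Zeitouni, O. (2010). \emph{An Introduction to Random Matrices}. Cambridge Univ.\ Press.

Bai, Z. D. and Yao, J. (2005). On the convergence of the spectral empirical process of Wigner matrices. \emph{Bernoulli} \textbf{11} 1059--1092.

Bakry, D., Gentil, I. and Ledoux, M. (2014). \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer.

Bourgade, P. (2022). Extreme gaps between eigenvalues of Wigner matrices. \emph{J. Eur.\ Math.\ Soc.} \textbf{24} 2823--2873.

Bourgade, P., Erd\H os, L., Yau, H.-T. and Yin, J. (2016). Fixed energy universality for generalized Wigner matrices. \emph{Comm.\ Pure Appl.\ Math.} \textbf{69} 1815--1881.

Bourgade, P. and Huang, J. (2026). Loop equations characterize random matrix statistics. arXiv:2607.07617.

Bourgade, P., Lopatto, P. and Zeitouni, O. (2023). Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices. arXiv:2312.13335.

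Bourgade, P., Mody, K. and Pain, M. (2022). Optimal local law and central limit theorem for $\beta$-ensembles. \emph{Comm.\ Math.\ Phys.} \textbf{390} 1017--1079.

Deift, P., Its, A., Krasovsky, I. and Zhou, X. (2007). The Widom--Dyson constant for the gap probability in random matrix theory. \emph{J. Comput.\ Appl.\ Math.} \textbf{202} 26--47.

Dyson, F. J. (1962). Statistical theory of the energy levels of complex systems. II. \emph{J. Math.\ Phys.} \textbf{3} 157--165.

Ehrhardt, T. (2006). Dyson's constant in the asymptotics of the Fredholm determinant of the sine kernel. \emph{Comm.\ Math.\ Phys.} \textbf{262} 317--341.

Ehrhardt, T. (2007). Dyson's constants in the asymptotics of the determinants of Wiener--Hopf--Hankel operators with the sine kernel. \emph{Comm.\ Math.\ Phys.} \textbf{272} 683--698.

Erd\H os, L., P\'ech\'e, S., Ram\'{\i}rez, J. A., Schlein, B. and Yau, H.-T. (2010). Bulk universality for Wigner matrices. \emph{Comm.\ Pure Appl.\ Math.} \textbf{63} 895--925.

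Erd\H os, L. and Xu, Y. (2023). Small deviation estimates for the largest eigenvalue of Wigner matrices. \emph{Bernoulli} \textbf{29} 1063--1079.

Erd\H os, L. and Yau, H.-T. (2015). Gap universality of generalized Wigner and $\beta$-ensembles. \emph{J. Eur.\ Math.\ Soc.} \textbf{17} 1927--2036.

Erd\H os, L., Yau, H.-T. and Yin, J. (2012). Rigidity of eigenvalues of generalized Wigner matrices. \emph{Adv.\ Math.} \textbf{229} 1435--1515.

Forrester, P. J. (1993). The spectrum edge of random matrix ensembles. \emph{Nuclear Phys.\ B} \textbf{402} 709--728.

Himwich, Z. (2026). Rising GUE eigenvalue process from a fixed level. arXiv:2604.27619.

Huang, J. (2022). Eigenvalues for the minors of Wigner matrices. \emph{Ann.\ Inst.\ Henri Poincar\'e Probab.\ Stat.} \textbf{58} 2201--2215.

Janson, S. (1995). Random regular graphs: asymptotic distributions and contiguity. \emph{Combin.\ Probab.\ Comput.} \textbf{4} 369--405.

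Johansson, K. (1998). On fluctuations of eigenvalues of random Hermitian matrices. \emph{Duke Math.\ J.} \textbf{91} 151--204.

Krasovsky, I. V. (2004). Gap probability in the spectrum of random matrices and asymptotics of polynomials orthogonal on an arc of the unit circle. \emph{Int.\ Math.\ Res.\ Not.} \textbf{2004} 1249--1272.

Landon, B., Lopatto, P. and Marcinek, J. (2020). Comparison theorem for some extremal eigenvalue statistics. \emph{Ann.\ Probab.} \textbf{48} 2894--2919.

Tao, T. and Vu, V. (2011). Random matrices: universality of local eigenvalue statistics. \emph{Acta Math.} \textbf{206} 127--204.

Valk\'o, B. and Vir\'ag, B. (2009). Continuum limits of random matrices and the Brownian carousel. \emph{Invent.\ Math.} \textbf{177} 463--508.

Valk\'o, B. and Vir\'ag, B. (2010). Large gaps between random eigenvalues. \emph{Ann.\ Probab.} \textbf{38} 1263--1279.

Wang, F.-Y. (1997). Logarithmic Sobolev inequalities on noncompact Riemannian manifolds. \emph{Probab.\ Theory Related Fields} \textbf{109} 417--424.

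Wigner, E. P. (1957). Statistical properties of real symmetric matrices with many dimensions. In \emph{Proc.\ Fourth Canadian Mathematical Congress} 174--184. Univ.\ Toronto Press.
\par}

\end{document}
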